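\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Theorem}[definition]{Theorem}
\newtheorem{Proposition}[definition]{Proposition}
\newtheorem{Lemma}[definition]{Lemma}
\newtheorem{Corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\pa}{\partial}
\newcommand{\e}{\mathbf e}

\title{A volume comparison approach to strong cosmic censorship\\ for H\"older continuous metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a globally hyperbolic spacetime satisfying the strong energy condition has a H\"older continuous extension only if tidal deformation remains H\"older continuous along a set of incomplete timelike geodesics of positive measure. It follows that strong cosmic censorship holds in every H\"older class for the spherically symmetric Einstein--Maxwell--scalar field system with two asymptotically flat ends, where it is known to fail for continuous metrics. For this system we also find the exact threshold among continuous metrics with $s$ derivatives in $L^p$.
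\end{abstract}

\section{Introduction}

The singularity theorems of general relativity conclude that some causal geodesic is incomplete. They leave open whether spacetime ends there or only becomes too rough for classical differential geometry. This issue was raised by Hawking and Ellis (\cite[Sec.\ 8.4]{HE}), and it matters because the field equations still make sense for continuous metrics with square integrable first derivatives (\cite{GT}). One response has been to weaken the regularity assumed in the theorems. Causality theory was developed for continuous metrics in \cite{CG} and for $C^{1,1}$-metrics in \cite{KSSV,Mi}, and there are now singularity theorems for $C^1$-metrics, Lipschitz metrics and certain H\"older metrics (\cite{G,CGHKS,KRSV}).

The complementary problem is to decide how regular an extension of a given smooth spacetime can be. Timelike complete spacetimes have no continuous extension (\cite{GLS,MS}), and neither has the Schwarzschild spacetime (\cite{S1}; see \cite{Mo} for further examples). The strong cosmic censorship conjecture asserts that generic maximal globally hyperbolic developments are inextendible. Inside charged or rotating black holes, however, the metric does extend continuously across a Cauchy horizon (\cite{D1,DR,DL}), which is expected to be a weak null singularity (\cite{Lu}). For the spherically symmetric Einstein--Maxwell--scalar field system, Luk and Oh proved generic $C^2$-inextendibility (\cite{LO1,LO2}). Sbierski improved this to Lipschitz inextendibility (\cite{S3}) and later gave a Lipschitz criterion without symmetry (\cite{S4}). Generic $C^1$-inextendibility near Kerr is the subject of the recent preprint \cite{OA}.

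These inextendibility results for Cauchy horizons all concern extensions that carry a connection. Yet the known continuous extensions are expected to have only a logarithmic modulus of continuity, which suggests that censorship should hold in \emph{every} H\"older class. This cannot be read off in one coordinate system, since continuous extensions are far from unique (\cite{CS}). One needs a geometric quantity that detects the H\"older continuity of an unknown extension, in which there is no parallel transport and no geodesic equation.

A classical candidate is the tidal deformation of freely falling bodies. Tipler (\cite{T}) called a singularity strong if it crushes their volume to zero, and suggested that this is related to the absence of continuous extensions. Ori (\cite{O}) showed that the naive implication is false, and the relation between the two notions has remained open, cf.\ \cite[Sec.\ 1.1]{Mo}. Our aim is to establish such a relation, in a form precise enough to detect weak null singularities as well.

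For $0<s\le1$ and $1\le p\le\infty$ we say that a metric is of class $N^{s,p}$ if it is continuous and, in every chart,
\[
\|g(\cdot+z)-g\|_{L^p(K)}\le C_K\|z\|^s\qquad\text{for compact $K$ and small $z$.}
\]
Thus $N^{s,\infty}$ is the H\"older class $C^{0,s}$, and $N^{s,p}$ contains $C^0\cap W^{s,p}_{\rm loc}$. Along a timelike geodesic we write normal Jacobi fields in a parallel orthonormal frame. A \emph{Lagrange tensor} is a matrix solution $A$ of the Jacobi equation with $A^TA'$ symmetric; it describes an infinitesimal irrotational ball of dust.

\begin{definition}
Let $0<\alpha<1$. A future inextendible timelike geodesic $\gamma:[0,T)\to M$ with $T<\infty$ is \emph{$\alpha$-tame} if
\begin{itemize}
\item[(i)] $\int_0^T(T-t)^{1-\alpha}\big(|J'|^2+|\Ric(\dot\gamma,\dot\gamma)|\big)\,dt<\infty$ for every normal Jacobi field $J$, and
\item[(ii)] some Lagrange tensor converges to an invertible matrix as $t\to T$.
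\end{itemize}
It is \emph{tame} if it is $\alpha$-tame for some $\alpha$.
\end{definition}

\noindent
By (i) and the Cauchy--Schwarz inequality, all normal Jacobi fields belong to $C^{0,\alpha/2}([0,T])$.

\begin{Theorem}\label{main}
Let $(M,g)$ be a smooth globally hyperbolic spacetime such that, for some $\Lambda\ge0$,
\begin{equation}\label{sec}
\Ric(X,X)\ge-\Lambda\qquad\text{for all unit timelike vectors }X.
\end{equation}
Suppose that $M$ has a future extension of class $N^{s,p}$ with $sp>1$, and put $\alpha=(s-1/p)/128$. Then there is a set of positive measure in $TM$ consisting of initial vectors of $\alpha$-tame geodesics.
\end{Theorem}

\noindent
No symmetry is assumed, and the extension need not satisfy any field equation, energy condition or causality condition. In particular, Tipler's suggestion is correct under \eqref{sec} for H\"older extensions (Cor.\ \ref{tipler}). Our main application is the following.

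\begin{Theorem}\label{scc}
Let $(M,g)$ be the maximal globally hyperbolic development of smooth, spherically symmetric, two-ended asymptotically flat data for the Einstein--Maxwell--scalar field system, belonging to the generic set $\mathcal G$ of Luk and Oh. Then $M$ has a future extension of class $N^{s,p}$ if and only if $sp\le1$. In particular, no future extension is H\"older continuous with any positive exponent, and no continuous future extension lies in $W^{1,p}_{\rm loc}$ with $p>1$ or in $H^s_{\rm loc}$ with $s>1/2$.
\end{Theorem}

\noindent
The extensions considered here are not required to be spherically symmetric. The proof also shows that the condition $sp>1$ in Th.\ \ref{main} is optimal. We make no such claim for the value of $\alpha$.

\medskip\noindent
The idea is that, at a small distance $r$ from the boundary of an extension, the metric is on average within a power of $r$ of a constant one. Volume comparison converts this into a statement about most geodesics at scale $r$, and Liouville's theorem lets us follow the same geodesics through all scales. Averaging over the geodesic flow under a Ricci bound goes back to Colding (\cite{Co}), and we use the argument of the Cheeger--Colding segment inequality (\cite{CC}; see \cite{GKOS,CGHKS} for Lorentzian versions). Comparison with Minkowskian volumes was used as an obstruction to extensions by Le (\cite{Le}), under additional causal assumptions on the extension.

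\medskip\noindent
Section \ref{comp} contains the estimate at a single scale. In section \ref{ext} we prove Th.\ \ref{main}, and in section \ref{cens} we deduce Th.\ \ref{scc}. Section \ref{further} treats weak null singularities without symmetry.

\section{Comparison techniques}\label{comp}

Spacetimes are smooth, connected and time-oriented, of dimension $n=d+1\ge2$ and signature $(-+\dots+)$. We write $\|\cdot\|$ for the Euclidean norm of coordinate components, $B_\rho\subseteq\R^n$ for the ball of radius $\rho$ about $0$, and $\eta$ for the Minkowski metric. Along a timelike geodesic, not necessarily of unit speed, $R$ denotes the symmetric $d\times d$-matrix of $R(\cdot,\dot\gamma)\dot\gamma$ in a parallel orthonormal frame of $\dot\gamma^\perp$. The Jacobi equation is $J''+RJ=0$, and $\tr R=\Ric(\dot\gamma,\dot\gamma)$. Euclidean and Hilbert--Schmidt norms in this frame are written $|\cdot|$.

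\begin{remark}\label{facts}
We use two standard facts.
\begin{itemize}
\item[(i)] The geodesic flow preserves the Liouville measure $d\mu=|\det g(x)|\,dx\,dX$ on $TM$. The phrase `almost every geodesic' refers to $\mu$.
\item[(ii)] In a globally hyperbolic spacetime, the pairs $x\ll y$ that are joined by a unique maximising geodesic, along which they are not conjugate, form an open set of full measure among all pairs $x\ll y$. On this set the geodesic depends smoothly on its endpoints (see \cite[Ch.\ 9]{BEE}, \cite[Sec.\ 3]{Mc}).
\end{itemize}
\end{remark}

Let $\gamma:[0,1]\to M$ be a timelike geodesic with no point conjugate to $\gamma(0)$. Let $A''+RA=0$, $A(0)=0$, $A'(0)=I$, and put
\[
j(t):=t^{-d}\det A(t),\qquad W(t):=A'(t)A(t)^{-1}-t^{-1}I.
\]
Then $j(t)$ is the Jacobian of $\exp_{\gamma(0)}$ at $t\dot\gamma(0)$ with respect to the metric volumes. The matrix $W$ is symmetric, $W=O(t)$, $(\log j)'=\tr W$, and
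\begin{equation}\label{ricc}
R=-W'-2t^{-1}W-W^2.
\end{equation}
We need Bishop's inequality together with its remainder term.

\begin{Lemma}\label{bishop}
If $\tr R\ge-4\eps$ with $\eps\ge0$, then $j(1)\le e^\eps j(t)$ for all $t\in(0,1]$, and
\[
\int_0^1t(1-t)|W|^2\,dt\le\Delta(\gamma):=\frac{e^\eps}{j(1)}-1 .
\]
\end{Lemma}
\begin{proof}
The trace of \eqref{ricc} reads $(t^2\tr W)'=-t^2(|W|^2+\tr R)$. Hence
\[
(\log j)'(t)\le\tfrac43\eps t-t^{-2}\int_0^t\theta^2|W(\theta)|^2\,d\theta .
\]
Integration over $[t,1]$ gives the first claim. Integration over $[0,1]$ bounds the integral in the second claim by $\log(e^\eps/j(1))\le\Delta(\gamma)$.
\end{proof}

Put $V:=\{X\in\R^n:\|X-\pa_0\|\le1/10\}$. The point of the next result is that its constants do not depend on any derivative of the metric.

\begin{Proposition}\label{local}
There are $\delta,C>0$, depending only on $n$, with the following property. Let $0<\eps\le1$, let $g$ be a smooth metric on $B_{10}$ and let $\bar g$ be a constant one. Assume that $\|g-\eta\|\le\delta$, $\|\bar g-\eta\|\le\delta$, and
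\[
\int_{B_{10}}\|g-\bar g\|\,dx\le\eps,\qquad \Ric_g\ge-\eps\ \text{ on unit timelike vectors}.
\]
Then for all $(x,X)\in B_1\times V$ outside a Borel set of measure at most $C\eps^{1/16}$, the geodesic $\gamma$ with initial vector $(x,X)$ exists on $[0,1/4]$, and there $R=F'+S$ with smooth symmetric matrices $F,S$ such that
\[
\int_0^{1/4}\big(\|\dot\gamma-X\|+|F|^2+|S|\big)\,dt\le C\eps^{1/16}.
\]
\end{Proposition}
\begin{proof}
For small $\delta$ the cones of $g$ lie inside those of $-4(dx^0)^2+d\vec x^{\,2}$. The set $\mathcal D=\{|x^0|+\|\vec x\|/2<5\}$ is a diamond of the latter metric, hence globally hyperbolic for $g$, and $B_4\subseteq\mathcal D\subseteq B_{10}$. Let $\mathcal P=B_2\times V$, equipped with Lebesgue measure. For almost every $(x,w)\in\mathcal P$, Rem.\ \ref{facts} gives a maximising geodesic $\gamma=\gamma_{x,w}:[0,1]\to\mathcal D$ from $x$ to $y=x+w$. Its length $\tau$ and the $\bar g$-length $\bar\tau$ of $w$ both lie in $[1/2,2]$, so Lemma \ref{bishop} applies to $\gamma$.

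\medskip\noindent
\emph{Step 1: maximisers do not concentrate.} For fixed $x$ and $t\ge1/2$, the map $y\mapsto\gamma(t)$ is injective, because timelike maximisers have no corners. Its Jacobian is $t^nj(t)/j(1)\ge2^{-n}e^{-\eps}$. For $t\le1/2$ the same lower bound holds for $x\mapsto\gamma(t)$ with $y$ fixed. Therefore
\[
\omega(x,w):=\int_0^1\Big(\|g-\bar g\|(\gamma(t))+\|g-\bar g\|(x+tw)\Big)\,dt
\qquad\text{satisfies}\qquad\int_{\mathcal P}\omega\le C\eps .
\]

\noindent
\emph{Step 2: maximisers are almost straight.} Comparison with the straight segment gives $\tau\ge\bar\tau-C\omega$. The constant covector $\xi=-\bar g(w,\cdot)/\bar\tau$ is $g$-timelike, so $\xi=-k\,g(Z,\cdot)$ with $k>0$ and $Z$ a future directed $g$-unit vector field. Here $k\ge1/2$ and
\[
|k-1|+\|Z-w/\bar\tau\|\le C\|g-\bar g\|.
\]
Let $\vartheta(t)\ge0$ be the hyperbolic angle between $\dot\gamma$ and $Z$. Since $\bar\tau=\int_0^1\xi(\dot\gamma)\,dt=\tau\int_0^1k\cosh\vartheta\,dt$,
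\[
(\tau-\bar\tau)+\tau\int_0^1k(\cosh\vartheta-1)\,dt=\tau\int_0^1(1-k)\,dt\le C\omega .
\]
Hence $|\tau-\bar\tau|+\int_0^1(\cosh\vartheta-1)\,dt\le C\omega$. Moreover $\|\dot\gamma-\tau Z\|\le C\sinh\vartheta$ and $\sinh\vartheta\le(\cosh\vartheta-1)+\sqrt{2(\cosh\vartheta-1)}$. As $\omega$ is bounded, we obtain $\int_0^1\|\dot\gamma-w\|\,dt\le C\sqrt\omega$, and so
\begin{equation}\label{straight}
\int_{\mathcal P}\int_0^1\|\dot\gamma_{x,w}(t)-w\|\,dt\,dx\,dw\le C\sqrt\eps .
\end{equation}

\noindent
\emph{Step 3: maximisers fill most of phase space.} Put $\zeta=\eps^{1/4}$. By \eqref{straight} and the theorems of Fubini and Chebyshev, there are $t_0\in[1/4,1/2]$ and a Borel set $E\subseteq\mathcal P$ with $|\mathcal P\setminus E|\le C\zeta$ on which
\begin{equation}\label{onE}
\int_0^1\|\dot\gamma-w\|\,dt\le\zeta,\qquad\|\dot\gamma(t_0)-w\|\le\zeta .
\end{equation}
The map $\Psi(x,w)=(\gamma(t_0),\dot\gamma(t_0))$ is injective. By \eqref{onE} it sends $E$ into the $2\zeta$-neighbourhood $\mathcal K$ of the convex set $\{(x+t_0w,w):(x,w)\in\mathcal P\}$. This convex set has volume $|\mathcal P|$ and contains $B_1\times V$. Setting $d\nu=|\det g(x)\det g(x+w)|^{1/2}dx\,dw$, we thus have
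\begin{equation}\label{vol}
\mu(\mathcal K)\le|\det\bar g|\,|\mathcal P|+C\zeta\le\nu(E)+C\zeta .
\end{equation}
Now $\Psi$ is the composition of $(x,w)\mapsto(x,\exp_x^{-1}(x+w))$ with the geodesic flow. By Liouville's theorem, for every Borel set $E'\subseteq E$,
\begin{equation}\label{liou}
\mu(\Psi(E'))=\int_{E'}\frac{d\nu}{j(1)}=e^{-\eps}\int_{E'}(1+\Delta)\,d\nu .
\end{equation}
Taking $E'=E$ and using \eqref{vol} we find $\int_E\Delta\,d\nu\le C\zeta$. Since $\Delta\ge0$, the set $E'=E\cap\{\Delta\le\sqrt\zeta\}$ satisfies $\nu(E\setminus E')\le C\sqrt\zeta$. Then \eqref{vol} and \eqref{liou} give $\mu(\mathcal K\setminus\Psi(E'))\le C\sqrt\zeta$.

Every vector in $\Psi(E')$ has the asserted properties. Indeed, its geodesic is $\gamma(t_0+\cdot)$, and the velocity estimate follows from \eqref{onE}. By Lemma \ref{bishop}, $\int_{1/4}^{3/4}|W|^2\,dt\le C\eps^{1/8}$. In view of \eqref{ricc} we may take $F=-W$ and $S=-2t^{-1}W-W^2$, shifted by $t_0$.
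\end{proof}

\section{Extensions and tidal deformation}\label{ext}

A \emph{$C^0$-extension} of $(M,g)$ is a smooth isometric embedding of $M$ as a proper open subset of a connected smooth manifold $\tilde M$ with a continuous Lorentzian metric, again denoted by $g$. Its future boundary $\pa^+M$ consists of those points of $\pa M$ that are endpoints of a smooth timelike curve in $\tilde M$ which otherwise lies in $M$ and is future directed there. We speak of a \emph{future extension} if $\pa^+M\ne\emptyset$. The following description is proved in \cite{S2}, see also \cite[Sec.\ 2.2]{S3}.

\begin{Proposition}\label{chart}
Let $\tilde M$ be a $C^0$-extension of a globally hyperbolic spacetime $M$, let $q\in\pa^+M$ and let $\delta>0$. There is a chart centred at $q$, with image $(-\eps_0,\eps_0)\times(-\eps_1,\eps_1)^d$ and $\|g-\eta\|\le\delta$, and a Lipschitz function $f:(-\eps_1,\eps_1)^d\to(-\eps_0,\eps_0)$ with $f(0)=0$, such that
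\[
\{x^0<f(\vec x)\}\subseteq M,\qquad\{x^0=f(\vec x)\}\subseteq\pa^+M.
\]
The graph of $f$ is achronal in the chart, and $\pa_0$ is future directed below it.
\end{Proposition}

Tameness will be obtained from the following lemma on ordinary differential equations.

\begin{Lemma}\label{ode}
Let $0<\alpha<1$ and $R=F'+S$ on $[0,T)$, where $F,S$ are smooth and symmetric and
\[
\int_0^T(T-t)^{1-\alpha}(|F|^2+|S|)\,dt<\infty .
\]
Then $\int_0^T(T-t)^{1-\alpha}|J'|^2\,dt<\infty$ for every solution of $J''+RJ=0$, and some Lagrange tensor has an invertible limit at $T$.
\end{Lemma}
\begin{proof}
With $P=J'+FJ$ and $Q=S+F^2$ the equation becomes
\[
J'=P-FJ,\qquad P'=FP-QJ.
\]
By Cauchy--Schwarz, $F$ is integrable. Choose $t_1$ with $\int_{t_1}^T(|F|+(T-t)|Q|)\,dt\le1/10$, and put $m(t)=\sup_{[t_1,t]}|J|$. Gronwall's lemma gives
\[
|P(t)|\le2|P(t_1)|+2m(t)\int_{t_1}^t|Q|,
\]
and then integration of the first equation gives
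\[
|J(t)-J(t_1)|\le2(T-t_1)|P(t_1)|+m(t)/5 .
\]
Thus $J$ is bounded and $|P|\le C(T-t)^{\alpha-1}$, which proves the first claim. In particular $J$ has a limit at $T$. If $P(t_1)=0$, the last estimate yields $|J(t)-J(t_1)|\le|J(t_1)|/4$. So the Lagrange tensor with $A(t_1)=I$ and $A'(t_1)=-F(t_1)$ has an invertible limit.
\end{proof}

Assume now the hypotheses of Th.\ \ref{main}, and fix a chart as in Prop.\ \ref{chart} with $\delta$ as in Prop.\ \ref{local}. By achronality we may assume that $f$ is $2$-Lipschitz, so $\varrho(x):=f(\vec x)-x^0$ is $3$-Lipschitz. Fix a small $a>0$, and for small dyadic numbers $r=2^{-k}$ put
\[
L_r:=\{x:\|\vec x\|<2a,\ r\le\varrho(x)<2r\},\qquad\sigma:=s-1/p,\qquad\beta:=\sigma/32=4\alpha .
\]
From here on constants may depend on the extension and on the chart, but not on $r$.

\begin{Lemma}\label{layer}
For small dyadic $r$ there is a Borel set $\mathcal E_r\subseteq L_r\times V$ with $\mu(\mathcal E_r)\le Cr^{1+\beta}$ and the following property. If $(x,X)\in(L_r\times V)\setminus\mathcal E_r$, then its geodesic exists on $[0,r/400]$, stays in the chart below the graph, and has $R=F'+S$ with $F,S$ smooth and symmetric and
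\begin{equation}\label{good}
\frac1r\int_0^{r/400}\|\dot\gamma-X\|\,dt+r\int_0^{r/400}(|F|^2+|S|)\,dt\le Cr^\beta .
\end{equation}
\end{Lemma}
\begin{proof}
Let $h=r/100$ and let $\{z_i\}$ be a maximal $h$-separated subset of $L_r$. The balls $U_i=z_i+B_{10h}$ lie in $\{r/2<\varrho<3r\}$ and have bounded overlap. Their union $U$ has volume at most $Cr$, and their number is at most $Cr^{-d}$. Let $\bar g_i$ be the mean of $g$ over $U_i$. By H\"older's inequality,
\[
\sum_i\int_{U_i}\|g-\bar g_i\|\le Cr^{-n}\int_{\|z\|\le20h}\int_U\|g(x+z)-g(x)\|\,dx\,dz\le Cr^s\,r^{1-1/p}.
\]
So the numbers $\eps_i=h^{-n}\int_{U_i}\|g-\bar g_i\|+\Lambda h^2$ satisfy $\sum_i\eps_i\le Cr^{\sigma-d}$.

If $\eps_i>r^{\sigma/2}$ we discard all of $(z_i+B_h)\times V$. The total measure of these sets is at most $Cr^{1+\sigma/2}$. For every other $i$ we apply Prop.\ \ref{local}, with $\eps=r^{\sigma/2}$, to the metric $h^{-2}g$ in the coordinates $(x-z_i)/h$. We rescale the parameter of geodesics by $h$ as well, so that velocities are unchanged. This gives \eqref{good} outside sets of total measure at most $Cr^{-d}r^nr^{\sigma/32}$.
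\end{proof}

\begin{proof}[Proof of Th.\ \ref{main}]
\emph{Step 1: choice of the geodesics.} Let $r_0$ be a small dyadic number and put $\mathcal E=\bigcup_{r\le r_0}\mathcal E_r$. Let $\varphi:TM\to[0,\infty)$ equal $1/\varrho$ on $\mathcal E$ and $0$ elsewhere. By Lemma \ref{layer}, $\int\varphi\,d\mu\le Cr_0^\beta$. For $z\in TM$ let $\Phi(z)$ be the integral of $\varphi$ along the orbit of $z$ under the geodesic flow, over those $t\in[0,4r_0]$ for which the orbit exists. By Liouville's theorem, $\int\Phi\,d\mu\le Cr_0^{1+\beta}$. On the other hand,
\[
\mathcal A=\{(x,X):x\in L_{r_0},\ \|\vec x\|<a,\ \|X-\pa_0\|\le1/20\}
\]
has measure at least $cr_0$ with $c>0$. Hence, for small $r_0$, the vectors $z\in\mathcal A\setminus\mathcal E$ with $\Phi(z)<10^{-4}$ form a set of positive measure. We show that the geodesic $\gamma$ of any such vector is $\alpha$-tame.

\medskip\noindent
\emph{Step 2: $\gamma$ reaches the boundary.} We construct times $0=t_0<t_1<\dots$ and dyadic numbers $r_j\le r_0$ with
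\[
(x_j,X_j):=(\gamma(t_j),\dot\gamma(t_j))\in(L_{r_j}\times V)\setminus\mathcal E .
\]
Suppose that $t_0,\dots,t_j$ have been constructed. Put $\ell_j=r_j/400$ and $I_j=[t_j,t_j+\ell_j]$. By \eqref{good}, $\|\gamma(t)-x_j-(t-t_j)X_j\|\le Cr_j^{1+\beta}$ on $I_j$. If $r_0$ is small, it follows that for $t\in I_j':=[t_j+\ell_j/4,t_j+\ell_j/2]$,
\begin{equation}\label{step}
\tfrac12(t-t_j)\le\varrho(x_j)-\varrho(\gamma(t))\le2(t-t_j),\qquad\|\gamma(t)-x_j\|\le2(t-t_j).
\end{equation}
We shall pick $t_{j+1}\in I_j'$. Summing \eqref{step} over this and the preceding steps shows that $t<4r_0$ and $\|\vec\gamma(t)\|<a+8r_0<2a$ on $I_j'$. It also shows that $\varrho$ decreases at each step by at least the factor $1-1/6400$. Thus the $r_i$ decay geometrically, and $\sum_{i\le j}r_i^\beta\le Cr_0^\beta$.

By \eqref{good} and Chebyshev's inequality, $\|\dot\gamma(t)-X_j\|\le Cr_j^\beta$ on a subset of $I_j'$ of measure at least $\ell_j/8$. The integral of $1/\varrho(\gamma(t))$ over this subset is at least $1/6400>\Phi(z)$. So it contains a time at which $(\gamma,\dot\gamma)\notin\mathcal E$, and we call this time $t_{j+1}$. Finally, $\|X_{j+1}-X_0\|\le Cr_0^\beta\le1/20$, so $X_{j+1}\in V$ and the induction continues.

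The $t_j$ converge to some $T\le4r_0$, and $\gamma(t)$ converges to a point of the graph as $t\to T$. Hence $\gamma$ is future inextendible in $M$. By \eqref{step}, $r_{j+1}\in\{r_j,r_j/2\}$ and $r_j/4\le T-t\le4r_j$ on $I_j$.

\medskip\noindent
\emph{Step 3: $\gamma$ is tame.} On $I_j$ we have $R=F_j'+S_j$ as in \eqref{good}, all expressed in one parallel frame. Let $\psi_0=1$. For $j\ge1$ let $\psi_j$ be a smooth function that rises from $0$ to $1$ within $[t_j,t_j+\ell_j/8]$, with $|\psi_j'|\le C/r_j$. The functions $\chi_j=\psi_j-\psi_{j+1}$ form a partition of unity on $[0,T)$, with $\chi_j$ supported in $I_j$ and $|\chi_j'|\le C/r_j$. Then $R=F'+S$, where
\[
F=\sum_j\chi_jF_j,\qquad S=\sum_j(\chi_jS_j-\chi_j'F_j).
\]
By \eqref{good} and Cauchy--Schwarz,
\[
\int_{I_j}\big(|F_j|^2+|S_j|+|\chi_j'||F_j|\big)\,dt\le Cr_j^{\beta/2-1}.
\]
Since $\tr R$ is bounded below by \eqref{sec}, an integration by parts gives the same bound for $\int\chi_j|\tr R|\,dt$ when $j\ge1$. We multiply by $r_j^{1-\alpha}$ and sum over $j$. As $\beta/2-\alpha=\alpha>0$, this yields
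\[
\int_0^T(T-t)^{1-\alpha}\big(|F|^2+|S|+|\tr R|\big)\,dt<\infty .
\]
Lemma \ref{ode} completes the proof.
\end{proof}

Following \cite{T}, an incomplete timelike geodesic is called \emph{Tipler strong} if $\liminf_{t\to T}|\det A(t)|=0$ for every Lagrange tensor that is invertible near $T$.

\begin{Corollary}\label{tipler}
Let $M$ be globally hyperbolic and satisfy \eqref{sec}. Suppose that almost every future incomplete timelike geodesic is Tipler strong or carries an unbounded normal Jacobi field. Then $M$ has no future extension of class $N^{s,p}$ with $sp>1$.
\end{Corollary}

\section{Strong cosmic censorship}\label{cens}

We now let $n=4$ and consider spherically symmetric metrics
\[
g=-\Omega^2\,du\,dv+r^2g_{S^2},
\]
where $u,v$ increase to the future. From now on $r$ denotes the area radius. The link with tameness does not depend on the field equations.

\begin{Lemma}\label{radius}
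Let $\gamma:[0,T)\to M$ be $\alpha$-tame with angular momentum $L\ne0$. Then $r\circ\gamma\in C^{0,\alpha/2}([0,T])$, and its limit at $T$ is positive.
\end{Lemma}
\begin{proof}
We may assume that $\gamma$ lies in the equatorial hypersurface, with azimuth $\psi$ and $r^2\dot\psi=L$. This hypersurface is totally geodesic, so its unit normal $E$ is parallel along $\gamma$. Two of the rotational Killing fields restrict to the normal Jacobi fields $J_1=r\cos\psi\,E$ and $J_2=r\sin\psi\,E$. Since $r=(|J_1|^2+|J_2|^2)^{1/2}$, the first claim follows.

Let $A$ be a Lagrange tensor with invertible limit. Near $T$, the tensor $\tilde A(t)=A(t)\int_t^T(A^TA)^{-1}$ is again Lagrange, and every normal Jacobi field has the form $Ac+\tilde A\tilde c$ with constant vectors $c,\tilde c$. Such a field tends to zero only if $c=0$. Hence any two normal Jacobi fields tending to zero have vanishing Wronskian. But $\langle J_1,J_2'\rangle-\langle J_1',J_2\rangle=L\neq0$.
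\end{proof}

For a real massless scalar field $\phi$ and a Maxwell field of constant charge $\e$, the field equations are
\begin{align}
\pa_u\pa_v(r^2)&=\tfrac12\Omega^2(\e^2r^{-2}-1),\label{wr}\\
\pa_v(r\pa_u\phi)&=-\pa_ur\,\pa_v\phi,\qquad\pa_u(r\pa_v\phi)=-\pa_vr\,\pa_u\phi,\label{wphi}\\
\pa_u\pa_v\log\Omega&=-\pa_u\phi\,\pa_v\phi+r^{-2}\pa_ur\,\pa_vr+\tfrac14\Omega^2r^{-2}(1-2\e^2r^{-2}),\label{wom}\\
\pa_u(\Omega^{-2}\pa_ur)&=-r\Omega^{-2}(\pa_u\phi)^2,\qquad\pa_v(\Omega^{-2}\pa_vr)=-r\Omega^{-2}(\pa_v\phi)^2.\label{ray}
\end{align}
Solutions satisfy \eqref{sec} with $\Lambda=0$. We put $D:=g(\nabla r,\nabla r)=-4\Omega^{-2}\pa_ur\,\pa_vr$.

Luk and Oh consider admissible two-ended asymptotically flat data on $\R\times S^2$ with $\e\neq0$, of arbitrary size. They construct a set $\mathcal G$ of such data which is open in a weighted $C^1$-topology and dense in a weighted $C^\infty$-topology (\cite[Sec.\ 3]{LO1}). We use the following properties from \cite[Secs.\ 4 and 5]{LO1}, which incorporate results of \cite{D1,D2,DR,Ko,LO2}.

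\begin{Theorem}\label{LO}
For data in $\mathcal G$, the future development is $\mathcal Q\times S^2$, where $\mathcal Q$ is a bounded, causally convex subset of the $(u,v)$-plane. The future boundary of $\mathcal Q$ consists of a possibly empty set $\mathcal S$, to which $r$ extends continuously by zero, a null segment in $\{v=0\}$ and a null segment in $\{u=0\}$. Let $\{u=u_H\}$ be the event horizon that ends on the first segment. The coordinates can be chosen such that:
\begin{itemize}
\item[(i)] For some $v_1<0$ we have $\pa_ur<0$, $r>|\e|$ and $0\le D\le C$ on $\mathcal Q\cap\{u\le u_H,\ v\ge v_1\}$. Moreover $\int_{v_1}^0(\Omega^2/|\pa_ur|)(u_H,v)\,dv=\infty$.
\item[(ii)] There are $u_0>u_H$ arbitrarily close to $u_H$ such that the ray $\{u=u_0\}$ reaches $v=0$ and has the following properties there. The radius $r$ has a limit in $(0,|\e|)$, the functions $\pa_v\phi$ and $\pa_v\log\Omega$ are integrable, and for some $N>0$
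\begin{equation}\label{blow}
\int^0|v|\,\big|\log|v|\big|^N(\pa_v\phi)^2(u_0,v)\,dv=\infty .
\end{equation}
\end{itemize}
The same holds for the second segment with $u$ and $v$ interchanged.
\end{Theorem}

\noindent
Here $v$ is a Kruskal coordinate: $|v|$ is a multiple of $e^{-2\kappa_-\tilde v}$, where $\tilde v$ is advanced time and $\kappa_->0$ is the surface gravity of the inner horizon. Thus \eqref{blow} is the polynomially weighted lower bound $\int^\infty\tilde v^N(\pa_{\tilde v}\phi)^2\,d\tilde v=\infty$ of \cite{LO1}.

The next two lemmas are close to arguments in \cite{D2,LO1,S3}. We prove them in the form that we need.

\begin{Lemma}\label{exterior}
No timelike geodesic of finite length converges in $\overline{\mathcal Q}$ to a point $(u_*,0)$ with $u_*\le u_H$.
\end{Lemma}
\begin{proof}
Suppose that a unit speed geodesic does so. It eventually lies in the region of Th.\ \ref{LO} (i), where $m:=\Omega^2\dot u\dot v=1+L^2r^{-2}$ is bounded. Put $a=\dot v\,\pa_vr\ge0$ and $b=-\dot u\,\pa_ur>0$, so that $4ab=mD$. The geodesic equation, \eqref{wr} and \eqref{ray} give
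\[
\dot a=-r(\dot v\,\pa_v\phi)^2-G,\qquad\dot b=r(\dot u\,\pa_u\phi)^2+G,\qquad G=\frac m{4r}\Big(1-\frac{\e^2}{r^2}-D\Big)-\frac{DL^2}{2r^3}.
\]
Since $G\ge-CD\ge-C$, the function $a$ is bounded. Then $\dot b\ge-CD\ge-Cb$, so $b$ is bounded away from zero. Hence $\dot v\,\Omega^2/|\pa_ur|=m/b$ has a finite integral. By \eqref{ray}, $\Omega^2/|\pa_ur|$ is non-increasing in $u$, and this contradicts the last assertion of Th.\ \ref{LO} (i).
\end{proof}

\begin{Lemma}\label{rect}
Let $(u_*,0)$, $u_*>u_H$, be the limit of a future directed causal curve in $\mathcal Q$ along which $r$ has a positive limit. Choose $u_0<u_*$ as in Th.\ \ref{LO} (ii). Then for $v_0<0$ close to $0$, the functions $\log r$ and $\log\Omega$ are bounded on $\mathcal R=[u_0,u_*)\times[v_0,0)$, and $\pa_u\pa_v(r^2)$ and $\pa_u\pa_v\log\Omega$ are integrable on $\mathcal R$.
\end{Lemma}
\begin{proof}
By causal convexity, $\mathcal R\subseteq\mathcal Q$. By Th.\ \ref{LO} (i) and \eqref{ray}, $\pa_ur<0$ on $\mathcal R$. So $\sup_{\mathcal R}r<|\e|$ if $v_0$ is close to $0$, and \eqref{wr} gives $\pa_u\pa_v(r^2)\ge c\,\Omega^2$ with $c>0$. Integrating over subrectangles we see that both sides are integrable on $\mathcal R$.

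By \eqref{ray}, $r$ is eventually monotone along each past edge of $\mathcal R$. Hence $r$ extends continuously to $\overline{\mathcal R}$, with $r(u_*,0)>0$. After increasing $v_0$ we therefore have $\inf_{\mathcal R}r>0$. Integrating \eqref{wr} in one variable now gives
\[
|\pa_ur|/r\le a(u),\qquad|\pa_vr|/r\le b(v)\qquad\text{with integrable functions }a,b .
\]

Assume for the moment that
\begin{equation}\label{edge}
\pa_u\phi(\cdot,v_0)\text{ is integrable and }\log\Omega(\cdot,v_0)\text{ is bounded on }[u_0,u_*).
\end{equation}
Put $I(u,v)=\int_{u_0}^u|r\pa_u\phi|(u',v)\,du'$ and $K(u,v)=\int_{v_0}^v|r\pa_v\phi|(u,v')\,dv'$. By \eqref{wphi},
\[
|r\pa_u\phi|\le|r\pa_u\phi|(u,v_0)+aK,\qquad|r\pa_v\phi|\le|r\pa_v\phi|(u_0,v)+bI .
\]
Let $w=\exp(-2\int_{u_0}^ua-2\int_{v_0}^vb)$. On each compact rectangle $[u_0,u]\times[v_0,v]$, integration gives $\sup wI\le C+\frac12\sup wK$ and $\sup wK\le C+\frac12\sup wI$, with $C$ independent of $(u,v)$. So $I$ and $K$ are bounded, and consequently
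\begin{equation}\label{L1}
\sup_v|\pa_u\phi|\in L^1(u_0,u_*),\qquad\sup_u|\pa_v\phi|\in L^1(v_0,0).
\end{equation}
Thus the right-hand side of \eqref{wom} is integrable, and $\log\Omega$ is bounded.

It remains to verify \eqref{edge}. It is obvious if $(u_*,v_0)\in\mathcal Q$, so the lemma and \eqref{L1} are proved in that case. Otherwise $(u_*,v_0)$ is a boundary point outside $\mathcal S$. It then lies on the second null segment, beyond the second event horizon. We apply the case already proved to this point, with $u$ and $v$ interchanged, which is possible because $(u,v_0)\in\mathcal Q$ for $u_0\le u<u_*$. The resulting bounds hold on $\{v=v_0\}$ by continuity, and they give \eqref{edge}.
\end{proof}

\begin{proof}[Proof of Th.\ \ref{scc}]
Suppose that there is a future extension of class $N^{s,p}$ with $sp>1$. By Th.\ \ref{main} there is an $\alpha$-tame unit speed geodesic $\gamma$ with $L\ne0$. Its projection converges to a point of the future boundary of $\mathcal Q$. By Lemma \ref{radius} this point is not in $\mathcal S$. By symmetry and Lemma \ref{exterior} we may assume that it is $(u_*,0)$ with $u_*>u_H$, so that Lemma \ref{rect} applies.

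Let $(u,v)\in\mathcal R$ be the projection of $\gamma(t)$. Since $\Omega^2\dot u\dot v\ge1$ and $\Omega$ is bounded, Cauchy--Schwarz gives $T-t\le C|v|^{1/2}$. We use in turn the boundedness of the right-hand side of \eqref{wr}, the monotonicity of $r$ in $u$, and Lemma \ref{radius}:
\begin{align*}
r^2(u_0,v)-r^2(u_0,0)&\le r^2(u,v)-r^2(u,0)+C|v|\\
&\le r^2(u,v)-r^2(u_*,0)+C|v|\le C|v|^{\alpha/4}.
\end{align*}
This holds for all $v$ close to $0$.

Let $\mathcal F(v)=\int_{v_0}^v(\pa_v\phi)^2(u_0,v')\,dv'$. By \eqref{ray}, $-\pa_v(r^2)(u_0,v)\ge c\,\mathcal F(v)-C$ with $c>0$. As $\mathcal F$ is non-decreasing, integration over $[v,0)$ yields $|v|\mathcal F(v)\le C|v|^{\alpha/4}$. The interval $2^{-k-1}\le|v|\le2^{-k}$ therefore contributes at most $Ck^N2^{-k\alpha/4}$ to the integral in \eqref{blow}. So this integral is finite, a contradiction.

For the converse we use the known continuous extension. Apply Lemma \ref{rect} with both $u_0$ and $u_*$ as in Th.\ \ref{LO} (ii). Then $r^2$ and $\log\Omega$ are absolutely continuous on the closed past edges of $\mathcal R$ and have integrable mixed derivatives. Hence they are continuous on $\overline{\mathcal R}$ and belong to $W^{1,1}(\mathcal R)$. Continuing them as even functions of $v$ for $u_0<u<u_*$ gives a future extension of class $C^0\cap W^{1,1}_{\rm loc}$. Locally it satisfies
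\[
\|g(\cdot+z)-g\|_{L^p}^p\le C\|g(\cdot+z)-g\|_{L^1}\le C\|z\|\qquad(1\le p<\infty),
\]
so it is of class $N^{s,p}$ whenever $sp\le1$.
\end{proof}

\section{Further aspects of inextendibility}\label{further}

In spherical symmetry, Killing fields allowed us to recover the metric of the spheres from Jacobi fields. We now show that a similar recovery is possible without symmetry, provided the metric is regular in the directions tangent to the singular boundary.

\begin{definition}\label{rough}
Let $Y\subseteq\R^d$ be open, and let $(v,y)\in(-1,0)\times Y$ be coordinates on an open subset of $M$, with $v$ increasing to the future. We call $\{0\}\times Y$ a \emph{rough null boundary} if:
\begin{itemize}
\item[(i)] $g$ extends to a continuous Lorentzian metric on $(-1,0]\times Y$, with $\pa_yg$ bounded and $\pa_y^2g$ integrable;
\item[(ii)] the level sets of $v$ are null, and their generators are spanned by a smooth vector field $\underline L$ that is Lipschitz and nowhere zero up to $v=0$;
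\item[(iii)] for almost every $y$ there is no $\theta>0$ such that all components $g_{ij}=g(\pa_{y^i},\pa_{y^j})$ satisfy $g_{ij}(v,y)-g_{ij}(0,y)=O(|v|^\theta)$.
\end{itemize}
\end{definition}

\noindent
In a double null gauge
\[
g=-\Omega^2du\,dv+h_{AB}(d\vartheta^A-b^Adv)(d\vartheta^B-b^Bdv)
\]
one takes $y=(u,\vartheta)$ and $\underline L=\pa_u$. Condition (iii) then says that $h_{AB}$ fails to be H\"older continuous at $v=0$ in this particular gauge.

\begin{Theorem}\label{wns}
The tame geodesics that converge to a point of a given rough null boundary form a set of measure zero.
\end{Theorem}
\begin{proof}
Let $\gamma$ be a future directed unit speed timelike geodesic converging to such a point. Near that point some linear function of the coordinates is temporal, so a final segment of $\gamma$ has finite Euclidean length. Put $\xi_\mu=g_{\mu\nu}\dot\gamma^\nu$ and let $\xi=(\xi_1,\dots,\xi_d)$ be the tangential part. Since $g^{vv}=0$, the equation $\dot\xi_i=-\frac12\pa_ig^{\mu\nu}\xi_\mu\xi_\nu$ gives $\|\dot\xi\|\le C\|\xi\|\|\dot\gamma\|$. Hence $\xi$ is bounded.

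Next, $|g(\underline L,\dot\gamma)|$ is comparable to $\dot v$, and $\frac d{dt}g(\underline L,\dot\gamma)=\frac12(\mathcal L_{\underline L}g)(\dot\gamma,\dot\gamma)$. The tensor $\mathcal L_{\underline L}g$ is bounded, and it vanishes on $(\underline L,Z)$ for every tangential $Z$. Write $\dot\gamma=\dot v\,\pa_v+c\underline L+Z$ with $Z$ tangential and Euclidean-orthogonal to $\underline L$. Since $\dot\gamma$ is timelike, $\|Z\|^2\le C\dot v\|\dot\gamma\|$. Therefore $|(\mathcal L_{\underline L}g)(\dot\gamma,\dot\gamma)|\le C\dot v\|\dot\gamma\|$, and by Gronwall's lemma $\dot v=g^{vi}\xi_i$ is bounded above and away from zero.

We may thus use $v$ as parameter. Then $(y(v),\xi(v))$ solves Hamilton's equations for
\[
H(v,y,\xi)=-\xi_v=\frac{1+g^{ij}\xi_i\xi_j}{2g^{vi}\xi_i},
\]
which contain no $v$-derivative of $g$. Along $\gamma$ the derivatives $H_y,H_\xi,H_{y\xi},H_{\xi\xi}$ are bounded, and $\|H_{yy}\|\le C(1+\|\pa_y^2g\|)$. In particular $y$ and $\xi$ are Lipschitz up to $v=0$.

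By taking a countable union, it suffices to consider geodesics that stay in the chart for $v\ge v_1$ and satisfy $\|\xi\|\le k$ there, with $v_1$ and $k$ fixed. We measure them by $m=dy\,d\xi$. This measure is preserved by the Hamiltonian flow, and it defines the same null sets of geodesics as $\mu$. By Fubini's theorem, $\pa_y^2g$ is integrable along almost all of them. By Fatou's lemma, for open $O\subseteq Y$,
\[
m\{y(0)\in O\}\le\liminf_{v\to0}m\{y(v)\in O\}\le Ck^d|O|.
\]
So almost all of them end at a point where the property in Def.\ \ref{rough} (iii) holds.

Fix a geodesic with both properties. Its linearised Hamiltonian system has integrable coefficients. Hence it has bounded solutions $(\delta y_a,\delta\xi_a)$, $a=1,\dots,d$, with $\delta y_a^i(v)=\delta_a^i+O(|v|)$. The projections $J_a$ of $\delta y_a^i\pa_i$ to $\dot\gamma^\perp$ are normal Jacobi fields, and
\[
\langle J_a,J_b\rangle=(g_{ij}+\xi_i\xi_j)\,\delta y_a^i\,\delta y_b^j=g_{ab}(v,y(0))+\xi_a(0)\xi_b(0)+O(|v|).
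\]
If $\gamma$ were tame, the left-hand side would be H\"older continuous up to $v=0$, because $|v|$ is comparable to $T-t$. This contradicts Def.\ \ref{rough} (iii).
\end{proof}

Combining this with Th.\ \ref{main} we obtain:

\begin{Corollary}\label{nosym}
Let $M$ be globally hyperbolic and satisfy \eqref{sec}, as is the case in vacuum with any cosmological constant. Suppose that almost every future incomplete timelike geodesic either is Tipler strong or converges to one of countably many rough null boundaries. Then $M$ has no future extension of class $N^{s,p}$ with $sp>1$. In particular it has no H\"older continuous future extension.
\end{Corollary}

Def.\ \ref{rough} is modelled on the weak null singularities of \cite{Lu}, where $\pa_vh$ behaves like $|v|^{-1}|\log|v||^{-q}$ with $q>1$. We have not verified the hypotheses of Cor.\ \ref{nosym} for generic perturbations of Kerr, and strong cosmic censorship in vacuum is not claimed here. What the corollary shows is that such a verification may be carried out in coordinates of one's choice inside the smooth solution, with no reference to the extensions to be excluded.

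\begin{thebibliography}{99}\small
\bibitem{BEE} J.\ K.\ Beem, P.\ E.\ Ehrlich, K.\ L.\ Easley, \emph{Global Lorentzian Geometry}, 2nd ed., Marcel Dekker, 1996.
\bibitem{CGHKS} M.\ Calisti, M.\ Graf, E.\ Hafemann, M.\ Kunzinger, R.\ Steinbauer, Hawking's singularity theorem for Lipschitz Lorentzian metrics, Comm.\ Math.\ Phys.\ 406 (2025).
\bibitem{CS} P.\ Cameron, J.\ Sbierski, On the uniqueness of continuous spacetime extensions in 1+1 dimensions with applications to weak null singularities, preprint, 2025.
\bibitem{CC} J.\ Cheeger, T.\ H.\ Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, Ann.\ of Math.\ 144 (1996), 189--237.
\bibitem{CG} P.\ T.\ Chru\'sciel, J.\ D.\ E.\ Grant, On Lorentzian causality with continuous metrics, Class.\ Quantum Grav.\ 29 (2012), 145001.
\bibitem{Co} T.\ H.\ Colding, Shape of manifolds with positive Ricci curvature, Invent.\ Math.\ 124 (1996), 175--191.
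\bibitem{D1} M.\ Dafermos, The interior of charged black holes and the problem of uniqueness in general relativity, Comm.\ Pure Appl.\ Math.\ 58 (2005), 445--504.
\bibitem{D2} M.\ Dafermos, Black holes without spacelike singularities, Comm.\ Math.\ Phys.\ 332 (2014), 729--757.
\bibitem{DL} M.\ Dafermos, J.\ Luk, The interior of dynamical vacuum black holes I: The $C^0$-stability of the Kerr Cauchy horizon, Ann.\ of Math.\ 202 (2025).
\bibitem{DR} M.\ Dafermos, I.\ Rodnianski, A proof of Price's law for the collapse of a self-gravitating scalar field, Invent.\ Math.\ 162 (2005), 381--457.
\bibitem{GLS} G.\ J.\ Galloway, E.\ Ling, J.\ Sbierski, Timelike completeness as an obstruction to $C^0$-extensions, Comm.\ Math.\ Phys.\ 359 (2018), 937--949.
\bibitem{GT} R.\ Geroch, J.\ Traschen, Strings and other distributional sources in general relativity, Phys.\ Rev.\ D 36 (1987), 1017--1031.
\bibitem{G} M.\ Graf, Singularity theorems for $C^1$-Lorentzian metrics, Comm.\ Math.\ Phys.\ 378 (2020), 1417--1450.
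\bibitem{GKOS} M.\ Graf, E.-A.\ Kontou, A.\ Ohanyan, B.\ Schinnerl, Hawking-type singularity theorems for worldvolume energy inequalities, arXiv:2209.04347.
\bibitem{HE} S.\ W.\ Hawking, G.\ F.\ R.\ Ellis, \emph{The Large Scale Structure of Space-Time}, Cambridge University Press, 1973.
\bibitem{Ko} J.\ Kommemi, The global structure of spherically symmetric charged scalar field spacetimes, Comm.\ Math.\ Phys.\ 323 (2013), 35--106.
\bibitem{KRSV} M.\ Kunzinger, M.\ Reintjes, R.\ Steinbauer, I.\ Vega-Gonz\'alez, The Hawking singularity theorem for H\"older continuous metrics with $L^p$-bounded curvature, arXiv:2604.27023.
\bibitem{KSSV} M.\ Kunzinger, R.\ Steinbauer, M.\ Stojkovi\'c, J.\ A.\ Vickers, A regularisation approach to causality theory for $C^{1,1}$-Lorentzian metrics, Gen.\ Relativ.\ Gravit.\ 46 (2014), 1738.
\bibitem{Le} P.\ Le, Volume-distance-ratio asymptote and spacetime inextendibility, preprint, 2025.
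\bibitem{Lu} J.\ Luk, Weak null singularities in general relativity, J.\ Amer.\ Math.\ Soc.\ 31 (2018), 1--63.
\bibitem{LO1} J.\ Luk, S.-J.\ Oh, Strong cosmic censorship in spherical symmetry for two-ended asymptotically flat initial data I. The interior of the black hole region, Ann.\ of Math.\ 190 (2019), 1--111.
\bibitem{LO2} J.\ Luk, S.-J.\ Oh, Strong cosmic censorship in spherical symmetry for two-ended asymptotically flat initial data II. The exterior of the black hole region, Ann.\ PDE 5 (2019), 6.
\bibitem{Mc} R.\ J.\ McCann, Displacement convexity of Boltzmann's entropy characterizes the strong energy condition from general relativity, Camb.\ J.\ Math.\ 8 (2020), 609--681.
\bibitem{Mi} E.\ Minguzzi, Convex neighborhoods for Lipschitz connections and sprays, Monatsh.\ Math.\ 177 (2015), 569--625.
\bibitem{MS} E.\ Minguzzi, S.\ Suhr, Some regularity results for Lorentz--Finsler spaces, Ann.\ Global Anal.\ Geom.\ 56 (2019), 597--611.
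\bibitem{Mo} K.\ Mosani, $C^0$-inextendibility of a class of warped-product black hole spacetimes, arXiv:2606.25755.
\bibitem{OA} OpenAI, Generic $C^1$ future inextendibility near rotating subextremal Kerr spacetimes, preprint, 2026, github.com/openai/math.
\bibitem{O} A.\ Ori, Strength of curvature singularities, Phys.\ Rev.\ D 61 (2000), 064016.
\bibitem{S1} J.\ Sbierski, The $C^0$-inextendibility of the Schwarzschild spacetime and the spacelike diameter in Lorentzian geometry, J.\ Differential Geom.\ 108 (2018), 319--378.
\bibitem{S2} J.\ Sbierski, On the proof of the $C^0$-inextendibility of the Schwarzschild spacetime, J.\ Phys.\ Conf.\ Ser.\ 968 (2018), 012012.
\bibitem{S3} J.\ Sbierski, On holonomy singularities in general relativity and the $C^{0,1}_{\rm loc}$-inextendibility of spacetimes, Duke Math.\ J.\ 171 (2022), 2881--2942.
\bibitem{S4} J.\ Sbierski, Lipschitz inextendibility of weak null singularities from curvature blow-up, arXiv:2409.18838.
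\bibitem{T} F.\ J.\ Tipler, Singularities in conformally flat spacetimes, Phys.\ Lett.\ A 64 (1977), 8--10.
\end{thebibliography}

\end{document}
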